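\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\C{\mathbb C}
\newcommand\one{\mathbf 1}
\newcommand\av[1]{\langle #1\rangle}
\newcommand\PSF{\mathrm{PSF}}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Sharp Growth of Commutators]{Sharp Growth and Weak Type $(1,1)$ for Calder\'on and Christ--Journ\'e Commutators via Sparse Domination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the growth in $n$ of the norm of the commutator with kernel
$$\frac{\Omega((x-y)/|x-y|)}{|x-y|^d}\prod_{i=1}^n\int_0^1a_i(x+t(y-x))\,dt,$$
where $\Omega\in L^\infty(S^{d-1})$ has mean zero and the $a_i$ are complex-valued functions bounded by $1$. The growth is of order $\sqrt n$ when $\Omega$ is odd, as for the classical Calder\'on commutators, and of order $n$ otherwise. The commutators are of weak type $(1,1)$ for every order and in every dimension, with the same growth. The upper bounds come from a sparse bound, proved by the stopping-time and interpolation method of Conde-Alonso, Culiuc, Di Plinio and Ou and of Barron. Weighted estimates follow.
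\end{abstract}
\maketitle

\section{Introduction}

The $n$-th Calder\'on commutator is the singular integral on the line with kernel $(x-y)^{-n-1}\prod_{i=1}^n(A_i(x)-A_i(y))$, where the $A_i$ are Lipschitz. The growth of its norm with $n$ decides which power series in a difference quotient define bounded operators. Calder\'on treated the case $n=1$ in \cite{C1} and obtained exponential growth in \cite{C2}. Coifman, McIntosh and Meyer \cite{CMM} proved the bound $O(n^4)$, and with it the boundedness of the Cauchy integral on all Lipschitz graphs. Christ and Journ\'e \cite{CJ} lowered this to $O(n^{1+\epsilon})$. A linear bound for a single real-valued function, due to Mateu and Verdera, is reported in \cite{V}.

Our subject is the extension to $\R^d$ introduced in \cite{CJ}. Let $m_{x,y}a=\int_0^1a(x+t(y-x))\,dt$. Given $\Omega\in L^\infty(S^{d-1})$ with mean zero and complex-valued $a_1,\dots,a_n\in L^\infty(\R^d)$, set
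\begin{equation}\label{def}
\mathcal C_nf(x)=\int_{r_0<|x-y|<r_1}\frac{\Omega((x-y)/|x-y|)}{|x-y|^d}\prod_{i=1}^nm_{x,y}a_i\ f(y)\,dy .
\end{equation}
All our upper bounds are uniform in $0<r_0<r_1<\infty$. For $d=1$ this is the Calder\'on commutator with $A_i'=a_i$. For $d\ge2$ the factor $m_{x,y}a$ has no pointwise regularity, so the operator is rough even when $\Omega$ is smooth.

Christ and Journ\'e proved $L^p$ bounds with growth $n^{2+\epsilon}$. Seeger, Smart and Street \cite{SSS} improved this to $n^2\log^3(2+n)$, and also allowed $a_i\in L^{p_i}$. Weighted $L^p$ estimates are due to Hofmann \cite{H}. The weak type $(1,1)$ of $\mathcal C_1$, for regular kernels, was proved by Grafakos and Honz\'{\i}k \cite{GH} in the plane and by Seeger \cite{S2} in all dimensions. Sparse bounds for the related rough commutators built from difference quotients of a Lipschitz function appear in recent work of Chen and Wang \cite{CW}. As far as we know, two questions have remained open: the true growth in $n$, even for $d=1$, and the weak type $(1,1)$ for $n\ge2$ and $d\ge3$. We answer both.

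Let $N_p(n)$, $1<p<\infty$, be the supremum of $\|\mathcal C_n\|_{L^p\to L^p}$ over all truncations and all $a_i$ with $\|a_i\|_\infty\le1$. Define $N_1(n)$ in the same way with the $L^1\to L^{1,\infty}$ norm. Put
$$\Gamma_n=\sqrt n\ \text{ if $\Omega$ is odd},\qquad\Gamma_n=n\ \text{ otherwise}.$$

\begin{thm}\label{main}
Let $d\ge1$, let $\Omega\in L^\infty(S^{d-1})$ be nonzero with mean zero, and let $1\le p<\infty$. There are constants $c,C>0$ depending only on $d,p,\Omega$ such that
$$c\,\Gamma_n\le N_p(n)\le C\,\Gamma_n\qquad\text{for all }n\ge1 .$$
\end{thm}

\noindent The lower bounds are obtained with all $a_i$ equal to one unimodular function. We do not claim that these rates are optimal for real-valued $a_i$.

The upper bounds are consequences of sparse domination. A family $\mathcal S$ of cubes is \emph{sparse} if there are pairwise disjoint sets $E_Q\subset Q$ with $|E_Q|\ge(2\cdot3^d)^{-1}|Q|$. With $(f)_{p,Q}=(\fint_Q|f|^p)^{1/p}$, we write
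$$\PSF^{(1,p)}_{\mathcal S}(f,g)=\sum_{Q\in\mathcal S}|Q|\,(f)_{1,Q}\,(g)_{p,Q}.$$

\begin{thm}\label{sparse}
Let $\Omega\in L^\infty(S^{d-1})$ have mean zero, let $\|a_i\|_\infty\le1$, and let $1<p<\infty$. For bounded $f,g$ with compact support,
$$|\langle\mathcal C_nf,g\rangle|\le C_d\,(\Gamma_n+p')\,\|\Omega\|_\infty\,\sup_{\mathcal S}\PSF^{(1,p)}_{\mathcal S}(f,g).$$
\end{thm}

\begin{cor}\label{weights}
Under the same hypotheses, $\mathcal C_n$ is bounded on $L^q(w)$ for $1<q<\infty$ and $w\in A_q$, and from $L^1(w)$ to $L^{1,\infty}(w)$ for $w\in A_1$. The norms are $O(\Gamma_n)$.
\end{cor}

We follow the method that Barron \cite{B} used for rough bilinear singular integrals, which extends the work of Conde-Alonso, Culiuc, Di Plinio and Ou \cite{CCDO}. An abstract theorem reduces the sparse bound to an estimate on one stopping collection, and that estimate is proved by interpolating a bound that decays with one that does not. The method helps here in two ways. Localization to a top cube makes the $a_i$ square integrable, so Plancherel's theorem can replace the missing regularity. Also, the decaying bound loses a factor $n$ while the other loses nothing, so interpolation costs only $\log n$.

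The growth is therefore decided by the action of $\mathcal C_n$ on the constant function. There we use the fact that $z_1\cdots z_n$ is negligible on the polydisc unless $\sum(1-|z_i|^2)$ is bounded. This leaves room for about $n$ active scales. Their contributions are orthogonal when $\Omega$ is odd, and can be aligned when it is not.

\medskip
\noindent\textbf{Sample Application.} Let $a$ be real with $|a|\le1$, and replace the product in \eqref{def} by $e^{i\lambda m_{x,y}a}$. With $t=1+\lambda^2$ we have
$$e^{i\lambda z}=e^{-t}\sum_{n\ge0}\frac{t^n}{n!}\Big(1+\frac{i\lambda z}t\Big)^n,\qquad\Big|1+\frac{i\lambda a}t\Big|\le1+\frac1t .$$
Summing Theorem \ref{sparse} over $n$ gives the same sparse bound with $\Gamma_n$ replaced by $1+\lambda^2$, or by $1+|\lambda|$ for odd $\Omega$. (For the $L^2$ bound on the line, compare Murai \cite{M}.) By Fourier inversion, the operator with the factor $\Psi(m_{x,y}a)$ is of weak type $(1,1)$ for every $\Psi\in C^3[-1,1]$.

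\subsection{Structure of Paper}
Section 2 states the abstract theorem. Section 3 proves the estimate on stopping collections. Section 4 proves the $L^2$ bound and completes the proof of Theorem \ref{sparse}. Section 5 deduces Corollary \ref{weights} and Theorem \ref{main}. The abstract theorem is proved in Section 6, and the Appendix contains two routine lemmas on square functions.

\subsection{Notation and Definitions}
Implicit constants depend only on $d$ unless we say otherwise. The pairing $\langle f,g\rangle=\int fg$ is bilinear, $T^t$ is the transpose of $T$, and $\av f_Q$ is the average of $f$ on $Q$. We put $\tau_hu=u(\cdot+h)$ and
$$A_vu(x)=\int_0^1u(x-tv)\,dt=m_{x,x-v}u .$$
A dyadic cube $Q$ has side $2^{s_Q}$. We write $E_k$ for the conditional expectation on dyadic cubes of side $2^k$, and set $D_k=E_k-E_{k+1}$ and $D_L=\one_LD_{s_L-1}$. Finally, $M$ is the Hardy--Littlewood maximal operator.

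\section{An Abstract Sparse Theorem}

\subsection{Remark on Truncations}
Call a family $(K_j)_{j\in\Z}$ \emph{admissible} if only finitely many $K_j$ are nonzero, $K_j$ is supported in $\{2^{j-2}\le|v|\le2^j\}$, $\int K_j=0$, and $r\mapsto K_j(r\theta)$ has total variation at most $2^{-jd}$ for every $\theta\in S^{d-1}$. In particular $|K_j|\le2^{-jd}$. Let $a=(a_1,\dots,a_n)$ take values in the closed unit polydisc of $\C^n$, let $F(z)=z_1\cdots z_n$, and define
\begin{equation}\label{Tj}
T_jf(x)=\int K_j(v)\,F(A_va(x))\,f(x-v)\,dv .
\end{equation}
We write $T=\sum_jT_j$ and $T_{\le k}=\sum_{j\le k}T_j$.

Every truncation \eqref{def} equals $C_d\|\Omega\|_\infty T$ for some admissible family. We prove Theorem \ref{sparse} for all admissible families, with $\Gamma_n=\sqrt n$ if every $K_j$ is odd and $\Gamma_n=n$ otherwise. Note that $T_j^t$ again has the form \eqref{Tj}, with $K_j$ reflected.

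\subsection{The Abstract Theorem}
In this subsection the $T_j$ may be any integral operators, finitely many of them nonzero, with kernels bounded by $2^{-jd}\one_{|x-y|\le2^j}$.

A \emph{stopping collection} with dyadic top $Q$ is a family $\mathcal P$ of disjoint dyadic cubes in $3Q$, together with functions $b_L$, $L\in\mathcal P$, such that $b_L$ is supported in $L$, $\int b_L=0$ and $\|b_L\|_1\le|L|$. For $h$ supported in $3Q$, let $\|h\|_{\mathcal Y_p}$ be the supremum of $(h)_{p,S}$ over all cubes $S$ that contain a member of $\mathcal P$. For $s\ge1$ put
$$I_s(h)=\sum_{L\in\mathcal P:\ s_L+s\le s_Q}\big(|\langle T_{s_L+s}b_L,h\rangle|+|\langle T^t_{s_L+s}b_L,h\rangle|\big).$$

\begin{thm}\label{abstract}
Let $1<p<\infty$. Suppose that $\|T_{\le k}\|_{L^2\to L^2}\le C_T$ for all $k$, and that
\begin{equation}\label{local}
\sum_{s\ge1}I_s(h)\le C_L\,|Q|\,\|h\|_{\mathcal Y_p}
\end{equation}
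for every stopping collection and every $h$ supported in $3Q$. Then
$$|\langle Tf,g\rangle|\lesssim(1+C_T+C_L)\sup_{\mathcal S}\PSF^{(1,p)}_{\mathcal S}(f,g)$$
for all bounded $f,g$ with compact support.
\end{thm}

\noindent This is a form of \cite[Theorem C]{CCDO}, which is the linear case of \cite[Theorem 2]{B}. We include a short proof in Section 6.

\section{Estimates on a Stopping Collection}

\subsection{Averages Along Rays}
For $u\in C_c^\infty(\R^d)$ define
$$\omega_j(u;x,x')=\int_{S^{d-1}}\ \sup_{0<r\le2^j}2^{-j}\Big|\int_0^r\big(u(x'-t\theta)-u(x-t\theta)\big)\,dt\Big|\,d\theta .$$
The next lemma rests on Seeger's decomposition into sectors \cite{S1,S2}. The absolute value sits inside the integral over directions, and this is what allows us to treat products of any length.

\begin{lemma}\label{rays}
There is $\delta=\delta(d)>0$ with the following property. For every $u\in C_c^\infty$ and $s\ge1$ there is $W_u\ge0$ such that $\|W_u\|_2\lesssim2^{-\delta s}\|u\|_2$ and
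$$\omega_j(u;x,x')\lesssim W_u(x)+2^{-\delta s}\|u\|_\infty$$
for all $j,x,x'$ with $|x-x'|\le\sqrt d\,2^{j-s}$.
\end{lemma}

\begin{proof}
For $d=1$ we have $\omega_j\lesssim2^{-s}\|u\|_\infty$. Let $d\ge2$, and put $\eta=2^{-s/(2d+6)}$ and $\kappa=\eta^{1/(4d)}$. Choose a maximal $\eta/2$-separated set $\{e_\nu\}\subset S^{d-1}$, and partition the sphere into sets $\Theta_\nu$ within distance $\eta/2$ of $e_\nu$. Let $0\le\chi\le1$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define $u_\nu$ by
$$\widehat{u_\nu}(\xi)=\chi\Big(\frac{\xi\cdot e_\nu}{\eta|\xi|}\Big)\widehat u(\xi).$$
Each $\xi\ne0$ lies in the support of $O(\eta^{2-d})$ of these cutoffs, so $\sum_\nu\|u_\nu\|_2^2\lesssim\eta^{2-d}\|u\|_2^2$.

Let $M_\nu$ be the centered maximal operator over the dilates of a box with side $1$ in the direction $e_\nu$ and $d-1$ sides $\eta$. It is conjugate to the maximal operator over cubes by a linear map, so it is bounded on $L^2$ uniformly in $\nu$ and $\eta$. Set
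$$W_u=\kappa^{1-d}\eta^{d-1}\sum_\nu M_\nu Mu_\nu .$$
There are $O(\eta^{1-d})$ terms, so Cauchy--Schwarz gives $\|W_u\|_2\lesssim\kappa^{1-d}\eta^{1/2}\|u\|_2\le\eta^{1/4}\|u\|_2$.

Fix $j$, put $\rho=2^{j-s/2}$, and let $P$ be the Fourier multiplier $\chi(\rho|\xi|)$. Since $\|\nabla Pu\|_\infty\lesssim\rho^{-1}\|u\|_\infty$, we have $\omega_j(Pu;x,x')\lesssim2^{-s/2}\|u\|_\infty$. For $u-Pu$ we estimate the rays from $y=x$ and $y=x'$ separately. The range $t\le\kappa2^j$ contributes $O(\kappa\|u\|_\infty)$. In the remaining range, for $\theta\in\Theta_\nu$, we write
$$u-Pu=(1-P)u_\nu+(1-P)(u-u_\nu).$$

The first term is $O(Mu_\nu)$ pointwise. The points $y-t\theta$ with $\theta\in\Theta_\nu$ and $t\le2^j$ lie in a box centered at $x$ with sides $C2^j$ and $C\eta2^j$. Polar coordinates at $y$ therefore give
$$2^{-j}\int_{\Theta_\nu}\int_{\kappa2^j}^{2^j}Mu_\nu(y-t\theta)\,dt\,d\theta\lesssim\kappa^{1-d}\eta^{d-1}M_\nu Mu_\nu(x),$$
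and the sum over $\nu$ is $W_u(x)$.

The second term equals $\theta\cdot\nabla w$, where $\widehat w=\mathfrak m\widehat u$ and
$$\mathfrak m(\xi)=\frac{1-\chi(\rho|\xi|)}{i\,\xi\cdot\theta}\Big(1-\chi\Big(\frac{\xi\cdot e_\nu}{\eta|\xi|}\Big)\Big).$$
On the support of $\mathfrak m$ we have $|\xi|\ge1/\rho$ and $|\xi\cdot\theta|\ge\eta|\xi|/2$, so $|\partial^\alpha\mathfrak m|\lesssim_\alpha(\eta|\xi|)^{-1-|\alpha|}$. Using $d+1$ derivatives on each dyadic annulus, we find that the kernel of $\mathfrak m$ has $L^1$ norm $O(\eta^{-d-2}\rho)=O(\eta2^j)$. Hence the integral of $\theta\cdot\nabla w$ over any segment with direction $\theta$ is $O(\eta2^j\|u\|_\infty)$. The lemma follows with $2^{-\delta s}=\kappa$.
\end{proof}

\subsection{Cancellation and Interpolation}
From now on $T_j$ is given by \eqref{Tj}.

\begin{prop}\label{decay}
For every stopping collection, $I_s(h)\lesssim n2^{-\delta s}|Q|\,\|h\|_\infty$.
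\end{prop}

\begin{proof}
Let $\|h\|_\infty=1$. Only segments inside $3Q$ occur in $I_s(h)$, so we may replace $a$ by $a\one_{3Q}$. Each pairing in $I_s(h)$ is continuous under bounded a.e.\ convergence of $a$ and $h$. By mollification and Fatou's lemma we may thus assume that $a_i,h\in C_c^\infty(4Q)$. We claim that
\begin{equation}\label{osc}
|T_jh(x')-T_jh(x)|\lesssim\sum_{i=1}^n\omega_j(a_i;x,x')+n\,\omega_j(h;x,x').
\end{equation}

Write \eqref{Tj} in polar coordinates $v=r\theta$. Since $|F(z)-F(z')|\le\sum|z_i-z_i'|$ on the polydisc, and $r\ge2^{j-2}$, replacing $F(A_va(x'))$ by $F(A_va(x))$ costs at most a constant times the first term in \eqref{osc}. What remains is
$$\int_{S^{d-1}}\int_0^\infty K_j(r\theta)r^{d-1}F(A_{r\theta}a(x))\big(h(x'-r\theta)-h(x-r\theta)\big)\,dr\,d\theta .$$
We have $|\partial_rA_{r\theta}a_i|\le2/r$, so the factor in front of the difference has total variation $O(n2^{-j})$ in $r$. Integration by parts proves \eqref{osc}. The same bound holds for $T_j^t$.

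Now take $j=s_L+s$, and use $\int b_L=0$, \eqref{osc} and Lemma \ref{rays}. For every $x\in L$,
$$|\langle T_jb_L,h\rangle|+|\langle T_j^tb_L,h\rangle|\lesssim|L|\Big(\sum_iW_{a_i}(x)+nW_h(x)+n2^{-\delta s}\Big).$$
Average over $x\in L$, sum over the disjoint cubes $L\subset3Q$, and apply Cauchy--Schwarz. Each of $a_i$ and $h$ has $L^2$ norm $O(|Q|^{1/2})$, and the result follows.
\end{proof}

\begin{lemma}\label{interp}
Estimate \eqref{local} holds with $C_L\lesssim\log(2n)+p'$.
\end{lemma}

\begin{proof}
The size of the kernel gives $I_s(h)\lesssim|Q|\,\|h\|_{\mathcal Y_1}$, with no dependence on $n$. Let $\|h\|_{\mathcal Y_p}=1$ and $\lambda>0$. Then $\|h\one_{|h|>\lambda}\|_{\mathcal Y_1}\le\lambda^{1-p}$. Applying Proposition \ref{decay} to $h\one_{|h|\le\lambda}$, we get
$$I_s(h)\lesssim(\lambda^{1-p}+\lambda n2^{-\delta s})|Q| .$$
With $\lambda=(n2^{-\delta s})^{-1/p}$ this yields $I_s(h)\lesssim\min\{1,(n2^{-\delta s})^{1/p'}\}|Q|$. Now sum over $s$.
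\end{proof}

\section{The Commutators on $L^2$}

\subsection{The Product Function}
On the closed polydisc define the concave function
$$V(z)=1+\sum_{i=1}^n(1-|z_i|^2)\in[1,n+1].$$
We write $|h|$ for the Euclidean norm on $\C^n$.

\begin{lemma}\label{product}
Let $z$ and $z+h$ lie in the closed polydisc, and put $t=\sqrt n\,|h|/V(z)$. Then
$$|F(z+h)-F(z)|\lesssim t,\qquad|F(z+h)-F(z)-F'(z)h|\lesssim t^2,$$
and
\begin{equation}\label{convex}
\frac1{V(z+h)}\ge\frac1{V(z)}+\frac{2\operatorname{Re}(\bar z\cdot h)+|h|^2}{V(z)^2}.
\end{equation}
\end{lemma}

\begin{proof}
Since $|w_i|\le e^{-(1-|w_i|^2)/2}$, any product of at least $n-2$ distinct coordinates of a point $w$ in the polydisc is $O(e^{-V(w)/2})$. Therefore
$$|F'(w)h|\lesssim\frac{\sqrt n\,|h|}{V(w)},\qquad|F''(w)[h,h]|\lesssim\frac{n|h|^2}{V(w)^2}.$$
If $V(z+h)\ge V(z)/2$, then $V\ge V(z)/2$ on the whole segment by concavity, and Taylor's formula gives both bounds. Otherwise $V(z)/2<|z+h|^2-|z|^2\le2\sqrt n\,|h|$, so $t>1/4$. Both bounds then follow from $|F|\le1$ and $|F'(z)h|\lesssim t$. Finally, \eqref{convex} is the tangent line inequality for $x\mapsto1/x$.
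\end{proof}

Write $\Phi_v=F(A_va)$, so that $T_j1=\int K_j(v)\Phi_v\,dv$. Suppose that $a$ vanishes outside $5Q$. Then $\|a\|_2^2\lesssim n|Q|$. Since $|F(z)-F(z')|\le\sqrt n\,|z-z'|$, Lemma \ref{square}(a) gives
\begin{equation}\label{modulus}
\sum_j\fint_{|v|\le2^j}\|\tau_{2^jh}\Phi_v-\Phi_v\|_2^2\,dv\lesssim n^2|Q|\,|h|^{1/2},\qquad h\in\R^d .
\end{equation}

\subsection{Testing Estimates}

\begin{prop}\label{testing}
For every dyadic cube $Q$ we have $\int_Q|T_{\le s_Q}1|\lesssim\Gamma_n|Q|$.
\end{prop}

\begin{proof}
We may assume that $a$ vanishes outside $5Q$ and that $K_j=0$ for $j>s_Q$. Let $\ell=2^{s_Q}$.

\emph{Odd kernels.} Put $K=\sum K_j$. Since $\Phi_{-v}=\tau_v\Phi_v$,
\begin{equation}\label{odd}
T1=\frac12\int_{S^{d-1}}\int_0^\infty r^dK(r\theta)\,(\Phi_{r\theta}-\tau_{r\theta}\Phi_{r\theta})\,\frac{dr}r\,d\theta .
\end{equation}
Fix $\theta$ and a line with direction $\theta$, which we identify with $\R$. On this line $\Phi_{r\theta}$ becomes $\Phi_r(x)=F(\av a_{[x-r,x]})$. The function $G=1/V-1/(n+1)$ is convex, with $0\le G\le1$ and $G(0)=0$. By Jensen's inequality,
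$$0\le q(r):=\int_\R G(\av a_{[x-r,x]})\,dx\le\int_\R G(a)\lesssim\ell .$$

Let $0<\nu<1$. Split $I=[x-r,x]$ into an interval $I'$ of length $\nu r$, at either end, and the rest $I''$. Apply \eqref{convex} twice with $z=\av a_I$. The linear terms cancel, and Lemma \ref{product} gives
$$\nu G(\av a_{I'})+(1-\nu)G(\av a_{I''})-G(\av a_I)\gtrsim\frac\nu n\,|F(\av a_{I'})-F(\av a_I)|^2 .$$
The integral of the left side in $x$ is $\nu q(\nu r)+(1-\nu)q((1-\nu)r)-q(r)$. The integral of $q(\nu r)-q(r)$ against $dr/r$ over any compact interval telescopes, and is at most $\log(1/\nu)\sup q$. Taking $\nu=1/(1+u)$ with $u>0$, we obtain
\begin{align*}
\int_0^\infty\!\!\int_\R|F(\av a_{I'})-F(\av a_I)|^2\,dx\,\frac{dr}r&\lesssim n\ell\big(\log(1+u)+u\log(1+1/u)\big)\\
&\lesssim n\ell\,u^{1/2}.
\end{align*}

An interval of length $r$ and its translate by $ur$ lie at the two ends of an interval of length $(1+u)r$. Consequently
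$$\int_0^\infty\|\tau_{ur}\Phi_r-\Phi_r\|_{L^2(\R)}^2\,\frac{dr}r\lesssim n\ell\,|u|^{1/2},\qquad u\in\R .$$
We have $|r^dK(r\theta)|\lesssim1$. By Lemma \ref{orth} in dimension one, the inner integral in \eqref{odd} has squared $L^2$ norm $O(n\ell)$ on the line. Integrating over the parallel lines that meet $Q$, and then using Minkowski's inequality in $\theta$, we get $\|T1\|_{L^2(Q)}\lesssim\sqrt n\,|Q|^{1/2}$.

\emph{General kernels.} Introduce the operators and functions
\begin{gather*}
P_j=\fint_{|v'|\le2^j}A_{v'}\,dv',\qquad B_j=\int K_j(v)A_v\,dv,\\
U_j=T_j1,\qquad Z_j=\fint_{|v'|\le2^j}\Phi_{v'}\,dv'.
\end{gather*}
Then $U_j=(1-P_j)U_j+B_jZ_j+Y_j$, where
$$Y_j=\int K_j(v)\fint_{|v'|\le2^j}(A_{v'}\Phi_v-A_v\Phi_{v'})\,dv'\,dv .$$
Both $1-P_j$ and $B_j$ are convolutions with measures of integral zero and bounded mass, supported in $\{|x|\le2^j\}$. By \eqref{modulus} and Lemma \ref{orth}, the sums $\sum(1-P_j)U_j$ and $\sum B_jZ_j$ have $L^2$ norm $O(n|Q|^{1/2})$.

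To estimate $Y_j$ on a dyadic cube $R\subset Q$ of side $2^j$, expand $F$ about $\av a_{5R}$. The constant terms cancel, and so do the linear terms because $A_{v'}A_v=A_vA_{v'}$. Lemma \ref{product} leaves
$$\int_R|Y_j|\lesssim\frac{n\,\beta(R)}{V(\av a_{5R})^2},\qquad\beta(R)=\int_{3R}\fint_{|v|\le2^j}|A_va-\av a_{5R}|^2\,dv\,dx .$$
Splitting $a=(a-E_ja)+E_ja$, we see that
$$\beta(R)\lesssim\int_{3R}\fint_{|v|\le2^j}|A_v(a-E_ja)|^2\,dv\,dx+\int_{5R}|E_ja-\av a_R|^2 .$$
If $R\subset S$ are dyadic, then $\beta(R)$ does not change when $a$ is replaced by $(a-\av a_{5S})\one_{5S}$. Hence Lemma \ref{square}(b),(c) gives
$$\sum_{R\subset S}\beta(R)\lesssim\int_{5S}|a-\av a_{5S}|^2\le V(\av a_{5S})\,|5S| .$$
For $m\ge0$, apply this to the maximal cubes among those $R\subset Q$ with $2^m\le V(\av a_{5R})<2^{m+1}$. The cubes of this class contribute $O(n2^{-2m}\cdot2^m|Q|)$ to $\sum_j\int_Q|Y_j|$. Summing over $m$ finishes the proof.
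\end{proof}

\subsection{The $L^2$ Bound}
We need a $T(1)$ argument in which the roughness of the kernel costs only an additive power of $\log n$. We use the dyadic expansion of Figiel \cite{F} and of Beylkin, Coifman and Rokhlin \cite{BCR}.

\begin{prop}\label{L2}
For every admissible family, $\|T\|_{L^2\to L^2}\lesssim\Gamma_n$.
\end{prop}

\begin{proof}
We first record two facts, valid for $s\ge2$. For a dyadic cube $R$ of side $2^j$,
\begin{equation}\label{smooth}
\|\one_RD_{j-s}T_j\phi\|_2\lesssim(n2^{-\delta s})^{1/2}\|\phi\|_{L^2(3R)}.
\end{equation}
Indeed, this operator maps $L^\infty(3R)$ to $L^1$ with norm $O(n2^{-\delta s}|R|)$, by duality and Proposition \ref{decay} with top $R$. It maps $L^1$ to $L^\infty$ with norm $O(|R|^{-1})$. The Riesz--Thorin theorem gives \eqref{smooth}.

Next, for a dyadic cube $S$,
\begin{equation}\label{carl}
\sum_{R\subset S}\|\one_RD_{s_R-s}T_{s_R}1\|_2^2\lesssim n^22^{-s/2}|S| .
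\end{equation}
Here we may assume that $a$ vanishes outside $5S$. Then \eqref{carl} follows from \eqref{modulus}, because $\|D_kU\|_2^2\lesssim\fint_{|h|\le\sqrt d\,2^{k+1}}\|\tau_hU-U\|_2^2\,dh$.

Let $\|f\|_2=\|g\|_2=1$. By telescoping,
$$\langle Tf,g\rangle=\sum_k\big(\langle TE_kf,D_kg\rangle+\langle T^tE_{k+1}g,D_kf\rangle\big).$$
So it suffices to bound $\sum_k\langle Tf_k,D_kg\rangle$, where $f_k=E_kf$ for all $k$ or $f_k=E_{k+1}f$ for all $k$. Put $s_0=\lceil C\log(2n)\rceil$ with $C=C(d)$ large.

\emph{The scales $j=k+s$ with $s>s_0$.} On each dyadic cube $R$ of side $2^j$, write
$$D_kT_jf_k=D_kT_j(f_k-\av f_R)+\av f_RD_kT_j1 .$$
Sum the squared $L^2$ norms over $R$ and $k$. For the first term use \eqref{smooth} and Lemma \ref{square}(c). For the second use \eqref{carl} and the Carleson embedding theorem. By Cauchy--Schwarz, the total contribution of these scales is at most a constant times
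$$\sum_{s>s_0}\big((sn2^{-\delta s})^{1/2}+n2^{-s/4}\big)\lesssim1 .$$

\emph{The scales $j\le k+s_0$.} For a dyadic cube $L$ put $k=s_L-1$ and $T^L=T_{\le k+s_0}$. The remaining sum is
\begin{equation}\label{near}
\sum_L\langle T^L(f_k-\av f_L),D_Lg\rangle+\sum_L\av f_L\langle D_LT^L1,D_Lg\rangle .
\end{equation}
Let $o_s(L)=(f_k-\av f_L)_{2,2^{s+1}L}$. For $s\ge1$ we have $|T_{k+s}(f_k-\av f_L)|\lesssim o_s(L)$ on $L$.

For dyadic cubes $R,R'$ of side $2^k$ we have $|\langle T_{\le k}\one_R,\one_{R'}\rangle|\lesssim\Gamma_n|R|$. When $R\ne R'$ this follows from $\int_R\int_{R'}|x-y|^{-d}\lesssim|R|$. When $R=R'$ it follows from the same bound and Proposition \ref{testing}. Since $f_k$ and $D_Lg$ are constant on such cubes, we get
$$|\langle T^L(f_k-\av f_L),D_Lg\rangle|\lesssim|L|^{1/2}\|D_Lg\|_2\Big(\Gamma_no_0(L)+\sum_{s=1}^{s_0}o_s(L)\Big).$$
By Lemma \ref{square}(c), $\sum_L|L|o_s(L)^2\lesssim(1+s)^2$. So the first sum in \eqref{near} is $O(\Gamma_n+s_0^2)$.

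For the second sum, let $b_S=\sum_{L\subset S}D_LT^L1$ for each dyadic cube $S$. Compare it with
$$\sum_{L\subset S}D_LT_{\le s_S}1=\one_S\big(T_{\le s_S}1-\av{T_{\le s_S}1}_S\big).$$
The difference consists of terms $\pm D_LT_j1$ of two kinds. Those with $k+s_0<j\le s_S$ have total $L^2$ norm $O(|S|^{1/2})$, by \eqref{carl}. Those with $s_S<j\le k+s_0$ involve at most $s_0$ values of $k$ and $s_0$ values of $j$, so their total $L^2$ norm is $O(s_0^2|S|^{1/2})$.

By Proposition \ref{testing}, $\fint_S|b_S|\lesssim\Gamma_n+s_0^2$ for every $S$. On a dyadic cube $S'\subset S$ we have $b_{S'}=b_S-\av{b_S}_{S'}$. The John--Nirenberg inequality therefore gives
$$\sum_{L\subset S}\|D_LT^L1\|_2^2=\|b_S\|_2^2\lesssim(\Gamma_n+s_0^2)^2|S| .$$
By Carleson embedding, the second sum in \eqref{near} is also $O(\Gamma_n+s_0^2)$. Finally, $s_0^2\lesssim\sqrt n\le\Gamma_n$.
\end{proof}

\subsection{The Sparse Bound}
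Each $T_{\le k}$ comes from an admissible family, so Proposition \ref{L2} gives $C_T\lesssim\Gamma_n$. Lemma \ref{interp} gives $C_L\lesssim\log(2n)+p'$. Theorem \ref{sparse} now follows from Theorem \ref{abstract}.

\section{Weighted Estimates and Sharpness}

\subsection{Upper Bounds -- Proof of Corollary \ref{weights}}
We use two known consequences of a $(1,p)$ sparse bound. The operator is bounded on $L^q(w)$ when $1<q<p'$ and $w\in A_q\cap RH_{(p'/q)'}$, by \cite{BFP}. It maps $L^1(w)$ to $L^{1,\infty}(w)$ when $w\in A_1\cap RH_p$, by \cite{FN}; see also \cite{CCDO} for $w=1$. Here $RH_r$ is the reverse H\"older class. In both cases the norm is at most the sparse constant times a factor depending only on $d,p,q,w$.

Every Muckenhoupt weight lies in some $RH_r$ with $r>1$, so these conditions hold once $p$ is close to $1$. This proves Corollary \ref{weights}. The case $w=1$ gives the upper bounds in Theorem \ref{main}.

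\subsection{Lower Bounds}
In this subsection constants may depend on $\Omega$. It suffices to prove $N_2(n)\gtrsim\Gamma_n$. Indeed, if $1\le p<\infty$ and $p\ne2$, choose $q>1$ on the other side of $2$. Marcinkiewicz interpolation gives $N_2\lesssim_{p,q}N_p^{\vartheta}N_q^{1-\vartheta}$ with $0<\vartheta<1$, and we know that $N_q(n)\lesssim_q\Gamma_n$. We may also assume $n\ge4$, since $a_i=1$ gives $N_2(n)\gtrsim1$.

The example adds one oscillation at a time, each at a much finer scale than the last. David's lower bound for the Cauchy integral \cite{D} is an earlier multiscale construction of this general kind.

Let $\sigma$ be the $2$-periodic function equal to $\pm1$ on $\pm(0,1)$. For $\gamma\in\{\pi/2,\pi\}$ put
$$\chi=e^{i\gamma\sigma/n},\qquad\rho=\cos^n(\gamma/n),\qquad\phi_r(y)=\Big(\int_0^1\chi(y-tr)\,dt\Big)^n .$$
Then $\rho\le1$ and $\rho^n\ge e^{-\gamma^2}$. The base of the power defining $\phi_r$ is $\cos(\gamma/n)+i\sin(\gamma/n)m$, where $m$ is the average of $\sigma$ between $y-r$ and $y$. So $\phi_r$ is a $\gamma$-Lipschitz function of $m$. In particular $|\phi_r-\rho|\lesssim1/|r|$, and $\|\phi_r-\phi_0\|_{L^2(-1,1)}\lesssim|r|^{1/2}$. Define
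$$H_\pm=\int_0^1(\phi_{\pm r}-\phi_0)\frac{dr}r+\int_1^\infty(\phi_{\pm r}-\rho)\frac{dr}r,\qquad H=\frac{H_+-H_-}2 .$$
The periodic function $H$ is locally in $L^2$. It has mean zero, because $\phi_{-r}$ is a translate of $\phi_r$.

For $e\in S^{d-1}$ and $N\ge1$ let $\chi_N(x)=\chi(Ne\cdot x)$. Let $B$ be the unit ball, and let $a$ be a finite product of such functions, with various $e$ and $N$. Then $|a|=1$ and $\|\tau_va-a\|_{L^2(B)}\le C_a|v|^{1/2}$ for $|v|\le1$. Thus
$$\mathcal Ta=\int_{|v|<1}\frac{\Omega(v/|v|)}{|v|^d}\big((A_va)^n-a^n\big)\,dv$$
converges in $L^2(B)$. It is the limit as $r_0\to0$ of $\mathcal C_n\one_{2B}$, with $r_1=1$ and all $a_i=a$. Hence $\|\mathcal Ta\|_{L^2(B)}\lesssim N_2(n)$. Put
$$\alpha(e)=\int_{S^{d-1}}\Omega(\theta)\operatorname{sgn}(\theta\cdot e)\,d\theta,\qquad\beta(e)=\int_{S^{d-1}}\Omega(\theta)\log\frac1{|\theta\cdot e|}\,d\theta .$$

\begin{lemma}\label{step}
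Fix $n$, $a$ and $e$, and let $\psi=\alpha(e)H+\beta(e)(\phi_0-\rho)$. As $N\to\infty$,
$$\mathcal T(a\chi_N)(x)=\rho\,\mathcal Ta(x)+a(x)^n\psi(Ne\cdot x)+o(1)\qquad\text{in }L^2(B).$$
\end{lemma}

\begin{proof}
The function $\mathcal T(a\chi_N)-\rho\mathcal Ta-a^n\mathcal T\chi_N$ is the integral over $|v|<1$ of $\Omega(v/|v|)|v|^{-d}\Delta_v$, where
$$\Delta_v=(A_v(a\chi_N))^n-\rho(A_va)^n-a^n\big((A_v\chi_N)^n-\rho\big).$$
If $a(x-tv)$ is replaced by $a(x)$ in the averages, $\Delta_v(x)$ becomes zero. So $\|\Delta_v\|_{L^2(B)}\le C_{a,n}|v|^{1/2}$, uniformly in $N$. If $v\cdot e\ne0$, then $A_v(a\chi_N)\to\cos(\gamma/n)A_va$ and $A_v\chi_N\to\cos(\gamma/n)$ pointwise, so $\Delta_v\to0$. By dominated convergence the integral is $o(1)$.

Next, put $R=N|\theta\cdot e|$ and let $\pm$ be the sign of $\theta\cdot e$. In polar coordinates,
$$\mathcal T\chi_N(x)=\int_{S^{d-1}}\Omega(\theta)\int_0^R(\phi_{\pm r}-\phi_0)(Ne\cdot x)\,\frac{dr}r\,d\theta .$$
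The inner integral is $H_\pm+(\rho-\phi_0)\log R$, evaluated at $Ne\cdot x$, up to an error in $L^2(B)$. The error is $O(1/R)$ for $R\ge1$ and $O(\log(2/R))$ for $R<1$, so its integral in $\theta$ tends to zero. Since $\Omega$ has mean zero, the terms $\log N$ and $(H_++H_-)/2$ drop out. What remains is $\psi(Ne\cdot x)$.
\end{proof}

The Fourier multiplier of the principal value kernel $\Omega(v/|v|)|v|^{-d}$ equals $\beta-\frac{i\pi}2\alpha$ on the unit sphere \cite[Ch.~II, \S4.2]{St}. So $\alpha\equiv0$ only if the odd part of $\Omega$ vanishes, and $\beta\equiv0$ exactly when the even part vanishes. We start from $a^{(0)}=1$ and set $a^{(k+1)}=a^{(k)}\chi_N$, taking $N$ very large at each step.

\emph{The case of odd $\Omega$.} Take $\gamma=\pi/2$ and fix $e$ with $\alpha(e)\ne0$. Let $0<y<1/2$. For $0<r<1/2$ we have $\phi_{-r}(y)=i$. Also $\phi_r(y)=i$ for $0<r\le y$, and $\phi_r(y)=-i+O(y/r)$ for $y<r<1/2$. Therefore $H(y)=-i\log(1/y)+O(1)$, and $\|H\|_{L^2(-1,1)}\gtrsim1$ uniformly in $n$.

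The functions $\psi(Ne\cdot x)=\alpha(e)H(Ne\cdot x)$ tend weakly to zero in $L^2(B)$, and their norms tend to a limit that is bounded below. By Lemma \ref{step} we can arrange that
$$\|\mathcal Ta^{(k+1)}\|_{L^2(B)}^2\ge\rho^2\|\mathcal Ta^{(k)}\|_{L^2(B)}^2+c,$$
with $c>0$ independent of $n$ and $k$. After $n$ steps, $N_2(n)^2\gtrsim n\rho^{2n}\gtrsim n$.

\emph{The case where $\Omega$ is not odd.} The function $\beta$ is not identically zero, and its mean over the sphere is zero by Fubini's theorem. After multiplying $\Omega$ by a unimodular constant, we can therefore find $e_+$ and $e_-$ with $\pm\operatorname{Re}\beta(e_\pm)>0$.

Take $\gamma=\pi$. Then $\phi_0=-1$, $(a^{(k)})^n=(-1)^k$, and $\psi$ has mean $-(1+\rho)\beta(e)$. Use $e_-$ when $k$ is even and $e_+$ when $k$ is odd. By Lemma \ref{step} we can arrange that
$$\operatorname{Re}\int_B\mathcal Ta^{(k+1)}\ge\rho\operatorname{Re}\int_B\mathcal Ta^{(k)}+c .$$
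After $n$ steps, $N_2(n)\gtrsim n\rho^n\gtrsim n$. This completes the proof of Theorem \ref{main}.

\section{Proof of Theorem \ref{abstract}}

For a dyadic cube $Q$ let $\Lambda_Q=\langle T_{\le s_Q}(f\one_Q),g\rangle$. We will find disjoint dyadic cubes $L\subset Q$, of total measure at most $|Q|/2$, such that
\begin{equation}\label{iterate}
\Big|\Lambda_Q-\sum_L\Lambda_L\Big|\lesssim(1+C_T+C_L)\,|Q|\,(f)_{1,3Q}\,(g)_{p,3Q}.
\end{equation}
This suffices. Cover the support of $f$ by finitely many disjoint dyadic cubes so large that $T_{\le s_Q}=T$, and iterate \eqref{iterate}. The iteration ends because $\Lambda_L=0$ for small $L$. The triples of the selected cubes form a sparse family.

To prove \eqref{iterate}, assume that $f,g$ are supported in $3Q$ and that $(f)_{1,3Q}=(g)_{p,3Q}=1$. For a large dimensional constant $C$, the open set $E=\{Mf>C\}\cup\{M(|g|^p)>C\}$ has measure at most $|Q|/2$. Decompose $E$ into dyadic Whitney cubes $L$, so that
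\begin{equation}\label{whitney}
10\cdot2^{s_L}\le\operatorname{dist}(x,E^c)\le C_d2^{s_L}\qquad(x\in L).
\end{equation}
Let $\mathcal P$ consist of those that meet $3Q$. They are contained in $3Q$, and $\|f\|_{\mathcal Y_1}+\|g\|_{\mathcal Y_p}\lesssim1$. The Calder\'on--Zygmund decomposition gives
$$f\one_Q=f_0+\sum_{L\in\mathcal P,\,L\subset Q}b_L,\qquad g=g_0+\sum_{L\in\mathcal P}b_L'.$$
Here $|f_0|+|g_0|\lesssim1$, and $b_L,b'_L$ are supported in $L$, have mean zero, and have $L^1$ norm $O(|L|)$.

Let $Q_j$ be $Q$ with the cubes $L\in\mathcal P$ of side at least $2^j$ removed. Then
$$\Lambda_Q-\sum_{L\in\mathcal P,\,L\subset Q}\Lambda_L=\sum_{j\le s_Q}\langle T_j(f\one_{Q_j}),g\rangle .$$
The functions $b_L$ contribute $\sum_L\sum_{s_L<j\le s_Q}\langle T_jb_L,g\rangle$, which is $O(C_L|Q|)$ by \eqref{local}. The pair $(f_0,g_0)$ contributes
$$\langle T_{\le s_Q}f_0,g_0\rangle-\sum_{L\subset Q}\langle T_{\le s_L}(f_0\one_L),g_0\one_{3L}\rangle=O(C_T|Q|).$$

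It remains to bound the terms $\langle T_j(f_0\one_{Q_j}),b_L'\rangle$. By \eqref{whitney} there is $c=c(d)\ge1$ with the following two properties. If $j\le s_L-c$, every point within distance $2^j$ of $L$ lies in a Whitney cube of side at least $2^j$, so the term vanishes. If $j\ge s_L+c$, no such point does, so $\one_{Q_j}$ may be omitted. These terms sum to $O(C_L|Q|)$ by \eqref{local} with $h=f_0$. Each of the $O(1)$ other values of $j$ contributes $O(|L|)$. This proves \eqref{iterate}.

\appendix
\section{Square Function Estimates}

\begin{lemma}\label{square}
Let $u\in L^2(\R^d)$ be scalar or vector-valued. For $h\in\R^d$, $\kappa\ge1$ and integers $m\ge0$,
\begin{align*}
\textup{(a)}\quad&\sum_j\fint_{|v|\le2^j}\|A_v(\tau_{2^jh}u-u)\|_2^2\,dv\lesssim|h|^{1/2}\|u\|_2^2,\\
\textup{(b)}\quad&\sum_j\fint_{|v|\le2^j}\|A_v(u-E_ju)\|_2^2\,dv\lesssim\|u\|_2^2,\\
\textup{(c)}\quad&\sum_{R\ \mathrm{dyadic}}|R|\fint_{\kappa R}|E_{s_R-m}u-\av u_R|^2\lesssim(m+\log^2(2\kappa))\|u\|_2^2 .
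\end{align*}
\end{lemma}

\begin{proof}
The multiplier of $A_v$ is bounded by $\min(1,2/|v\cdot\xi|)$. Its mean square over $|v|\le2^j$ is therefore $O(\min(1,t_j^{-1}))$, where $t_j=2^j|\xi|$. Part (a) follows from Plancherel's theorem and
$$\sum_j\min(1,t_j^{-1})\min(1,t_j|h|)^2\lesssim|h|^{1/2}.$$

For (b), let $l<j$ and $\lambda=2^{-(j+l)/2}$. By duality and Poincar\'e's inequality, the part of $D_lu$ with frequencies $|\xi|\le\lambda$ has norm $O(2^l\lambda\|D_lu\|_2)$. On the other frequencies we use the mean square bound. This gives
$$\fint_{|v|\le2^j}\|A_vD_lu\|_2^2\,dv\lesssim2^{-(j-l)/2}\|D_lu\|_2^2 .$$
Since $u-E_ju=\sum_{l<j}D_lu$, Young's inequality for sequences proves (b).

For (c), replacing $E_{s_R-m}u$ by $E_{s_R}u$ costs at most a constant times $\sum_j\|E_{j-m}u-E_ju\|_2^2=m\|u\|_2^2$. The remaining sum is at most a constant times
$$\sum_j\ \sup_{|h|\le\sqrt d\,\kappa2^j}\|\tau_hE_ju-E_ju\|_2^2 .$$
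Now $E_ju=\sum_{l\ge j}D_lu$. Since $D_lu$ is constant on cubes of side $2^l$, we have $\|\tau_hD_lu-D_lu\|_2\lesssim\min(1,|h|2^{-l})^{1/2}\|D_lu\|_2$. Young's inequality completes the proof.
\end{proof}

\begin{lemma}\label{orth}
Let $\mu$ be either $dr/r$ or $\sum_j\delta_{2^j}$ on $(0,\infty)$. Let $U_r\in L^2(\R^d)$, and let $\sigma_r$ be measures supported in $\{|x|\le r\}$, with integral zero and total variation $O(1)$, which vanish for $r$ outside a compact subset of $(0,\infty)$. If
$$\int\|\tau_{rh}U_r-U_r\|_2^2\,d\mu(r)\le B^2|h|^{1/2}\qquad\text{for all }h\in\R^d,$$
then $\|\int\sigma_r*U_r\,d\mu(r)\|_2\lesssim B$.
\end{lemma}

\begin{proof}
Let $w(t)=\min(t,t^{1/4})$, and integrate the hypothesis against $w(1/|h|)|h|^{-d}\,dh$. The right side gives $O(B^2)$. On the left, apply Plancherel's theorem and keep only $|h|\approx(r|\xi|)^{-1}$. We obtain
$$\iint w(r|\xi|)\,|\widehat{U_r}(\xi)|^2\,d\mu(r)\,d\xi\lesssim B^2 .$$
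Since $|\widehat{\sigma_r}(\xi)|\lesssim\min(1,r|\xi|)$, we have $\int|\widehat{\sigma_r}(\xi)|^2w(r|\xi|)^{-1}d\mu(r)\lesssim1$. The lemma follows from Cauchy--Schwarz in $r$.
\end{proof}

\end{document}
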